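\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Lefschetz theorems for positive currents in nef classes}
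\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Numerical data do not decide in general whether a nef class contains an effective divisor, whether it is rigid, or how singular its positive currents are. We show that on a projective manifold, for a nef class of numerical dimension $\nu$, all these questions are decided in dimension $\nu+1$.

The main result is a Lefschetz hyperplane theorem: every closed positive current in the restriction of the class to a general complete intersection of dimension greater than $\nu$ extends uniquely to the ambient manifold. The class may be transcendental, no regularity of the currents is assumed, and the bound on the dimension is optimal. The theorem has a version for basepoint free linear systems on compact K\"ahler manifolds. We also prove a Kodaira-type vanishing theorem for the difference of an ample and a nef line bundle, and deduce Lefschetz theorems for nonvanishing, semiampleness and nefness.
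\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Nonvanishing problems ask which closed positive currents, and in particular which effective divisors, belong to a given nef class. Let $X$ be a compact K\"ahler manifold and let $\alpha\in H^{1,1}(X,\R)$ be nef. We denote by $\sC(X,\alpha)$ the compact convex set of closed positive $(1,1)$-currents in $\alpha$, and by
$$\nd(\alpha):=\max\{k\mid\alpha^k\neq0\}$$
the numerical dimension of $\alpha$. The class is \emph{rigid} if $\sC(X,\alpha)$ is a point.

For rational adjoint classes, abundance says that $\alpha$ is pulled back from a variety of dimension $\nd(\alpha)$. H\"oring, Lazi\'c and Lehn \cite{HLL25} proved nonvanishing for adjoint classes of numerical dimension one on non-uniruled K\"ahler varieties with $\chi(X,\sO_X)\neq0$, and they studied the singularities of currents in parabolic classes on hyperk\"ahler manifolds. Their arguments rest on currents with minimal singularities, and they lead to rigid classes, see also \cite{LX24}. Proofs of several abundance conjectures and of the hyperk\"ahler SYZ conjecture have appeared since then in the preprints \cite{OAI26a,OAI26b,OAI26c,EM26}. We do not use these results.

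An arbitrary nef class need not be pulled back from anything. Mumford's ruled surfaces carry strictly nef line bundles of numerical dimension one, Serre's ruled surface carries a rigid nef curve \cite[Example~1.7]{DPS94}, and many irrational parabolic classes on hyperk\"ahler manifolds are rigid \cite{SSV23}. Very little is known about $\sC(X,\alpha)$ in this generality.

The goal of this paper is to show that one property of pullbacks is shared by all nef classes. If $\alpha$ is pulled back by a fibration whose fibres have dimension at least two, then a general hyperplane section still has connected fibres over the base, so it carries the same currents in the class $\alpha$ as $X$ does. We prove that this remains true when there is no fibration.

\subsection*{Positive currents on hyperplane sections}

Throughout the paper, \emph{almost every} member of a linear system refers to the Lebesgue measure. The following is our main result.

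\begin{thmA}\label{thm:A}
Let $X$ be a compact K\"ahler manifold, let $\alpha\in H^{1,1}(X,\R)$ be a nef class of numerical dimension $\nu$, and let $\Lambda$ be a basepoint free linear system on $X$ with cohomology class $H$. Assume that
$$\alpha^\nu\cdot H^2\neq0.$$
Then for almost every $S\in\Lambda$, all currents in $\sC(X,\alpha)$ can be restricted to $S$, and the restriction map
$$\sC(X,\alpha)\longrightarrow\sC(S,\alpha|_S)$$
is an affine homeomorphism. A current $T$ is less singular than a current $T'$ if and only if $T|_S$ is less singular than $T'|_S$.
\end{thmA}

When $H$ is ample, the hypothesis means that $\dim S>\nu$. Both this inequality and the nefness of $\alpha$ are needed, see Section~\ref{sec:examples}. We stress that the exceptional set of divisors does not depend on the current.

The closest earlier results lie at two extremes. For Hodge classes, Coman, Guedj and Zeriahi \cite{CGZ13} showed that positive currents extend from any subvariety, though not uniquely. Strict positivity is essential there: Matsumura \cite{Mat13} showed that such an extension property characterises ampleness. For pullbacks, Sommese \cite{Som76} showed that a fibration of relative dimension at least two on an ample divisor extends to the ambient manifold. Theorem~\ref{thm:A} may be seen as a transcendental counterpart of Sommese's theorem.

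In the next statement, a \emph{general complete intersection} is cut out successively by members of given basepoint free systems of ample divisors, each chosen outside a null set which may depend on the earlier choices.

\begin{corA}\label{cor:B}
Let $X$ be a projective manifold, let $\alpha\in H^{1,1}(X,\R)$ be a nef class of numerical dimension $\nu\geq1$, and let $S\subseteq X$ be a general complete intersection.
\begin{enumerate}[\normalfont (a)]
\item If $\dim S\geq\nu$, then a current in $\sC(X,\alpha)$ is determined by its restriction to~$S$.
\item If $\dim S\geq\nu+1$, then $\sC(X,\alpha)\simeq\sC(S,\alpha|_S)$. In particular, $\alpha$ is rigid if and only if $\alpha|_S$ is rigid, and $T\in\sC(X,\alpha)$ has minimal singularities if and only if $T|_S$ does.
\end{enumerate}
\end{corA}

Thus the positive currents in a nef class of numerical dimension one, which is the case studied in \cite{HLL25}, can always be read off on a surface when $X$ is projective.

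Uniqueness in Theorem~\ref{thm:A} comes from a maximum principle, which holds for pseudoeffective classes under an optimal hypothesis. We say that $\alpha$ is \emph{$H$-big} if $\alpha-cH$ is pseudoeffective for some $c>0$.

\begin{thmA}\label{thm:C}
Let $X$ be a compact K\"ahler manifold of dimension at least two, let $\theta$ be a smooth form in a pseudoeffective class $\alpha$, and let $\Lambda$ be a basepoint free linear system with class $H\neq0$. Then exactly one of the following holds.
\begin{enumerate}[\normalfont (a)]
\item The class $\alpha$ is $H$-big. In this case, on each member of $\Lambda$ some $\theta$-psh function is identically $-\infty$.
\item For every connected component $S$ of almost every member of $\Lambda$, the restriction $\PSH(X,\theta)\to\PSH(S,\theta)$ is well defined and continuous in the $L^1$-topologies, and for all $\varphi,\psi\in\PSH(X,\theta)$ we have
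$$\varphi\leq\psi\ \text{ on }S\quad\Longrightarrow\quad\varphi\leq\psi\ \text{ on }X.$$
\end{enumerate}
\end{thmA}

Let us describe the proofs. One can extend a current from $S$ to $X$ after adding a small K\"ahler class to $\alpha$, but the extensions degenerate as this class tends to zero. Our argument does not estimate these extensions. For Theorem~\ref{thm:C} we attach to each current with minimal singularities a \emph{leading measure}, which is the dominant term of its perturbed Monge--Amp\`ere measure. We prove a domination principle for this measure by adapting an envelope argument of Darvas, Di Nezza and Lu \cite{DDL23} and of Guedj and Lu \cite{GL21}.

For Theorem~\ref{thm:A} we move $S$ in a pencil, as in the restriction theorems of Mehta and Ramanathan for vector bundles. By Theorem~\ref{thm:C}, potentials on the members are controlled by their values near the base locus. There the pencil is almost a product. We use this to construct a global envelope for which nearly all of the fibrewise Monge--Amp\`ere mass lies on the contact set. Such an envelope is close to the fibrewise envelopes, and in the limit it extends them.

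\subsection*{Nonvanishing on hyperplane sections}

We do not know whether Theorem~\ref{thm:A} holds for \emph{every} smooth ample divisor $S$. For sections of line bundles no genericity is needed, because of the following vanishing theorem.

\begin{thmA}\label{thm:D}
Let $X$ be a projective manifold, let $A$ be an ample divisor and let $L$ be a nef divisor on $X$. Then
$$H^q(X,K_X+A-L)=0\quad\text{for all }q>\nd(L).$$
\end{thmA}

For semiample $L$ this follows from relative Kodaira vanishing and the Leray spectral sequence. In general we deduce it from Gao Chen's solution of the twisted $J$-equation \cite{Che21}.

\begin{corA}\label{cor:E}
Let $S$ be a smooth ample divisor on a projective manifold $X$ of dimension $n\geq3$, and let $L$ be a divisor on $X$.
\begin{enumerate}[\normalfont (a)]
\item Assume that $L$ is nef and $\nd(L)\leq n-2$. Then $L$ and $L|_S$ have isomorphic section rings, so $\kappa(X,L)=\kappa(S,L|_S)$. Moreover, $L$ is semiample, respectively numerically equivalent to an effective $\Q$-divisor, if and only if $L|_S$ is.
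\item Assume that $L|_S$ is nef and $\nd(L|_S)\leq n-3$. Then $L$ is nef and $\nd(L)=\nd(L|_S)$.
\end{enumerate}
\end{corA}

\section{Preliminaries}

In this section $(X,\omega)$ is a connected compact K\"ahler manifold of dimension~$n$, and $\theta$ is a smooth closed real $(1,1)$-form with pseudoeffective class. We use $dd^c=\frac{i}{\pi}\partial\overline\partial$, and we denote forms and their restrictions by the same letter. Our general references are \cite{Dem12,GZ17}.

\subsection{Quasi-psh functions}

Elements of $\PSH(X,\theta)$ are not identically $-\infty$, and we write $\theta_\varphi:=\theta+dd^c\varphi$. The functions with $\sup_X\varphi=0$ form a compact subset of $L^1(X)$. In particular, if $G\subseteq X$ has positive Lebesgue measure, then $\sup_X\varphi$ exceeds the average of $\varphi$ over $G$ by at most a constant depending on $G$ and $\theta$. An inequality between quasi-psh functions which holds almost everywhere holds everywhere.

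For a function $g$ on $X$, let $P_\theta(g)$ be the upper semicontinuous regularisation of the supremum of all $\theta$-psh functions $\varphi\leq g$. Set $V:=P_\theta(0)$. Then
\begin{equation}\label{eq:V}
\varphi\leq V+\sup\nolimits_X\varphi\quad\text{for all }\varphi\in\PSH(X,\theta),
\end{equation}
and $\varphi$ has \emph{minimal singularities} if $\varphi\geq V-A$ for some constant $A$. The difference of two such functions is defined and bounded outside the pluripolar set $\{V=-\infty\}$.

\subsection{Non-pluripolar products}

Products of closed positive $(1,1)$-currents are always non-pluripolar products \cite{BEGZ10}. They are multilinear, local in the plurifine topology, and they put no mass on pluripolar sets. We need three further properties.

\begin{enumerate}[\normalfont (N1)]
\item The total mass of a product of $n$ currents depends only on their classes and singularity types \cite{WN19}, \cite[Theorem~1.1]{DDL18}.
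\item If $u,v\in\PSH(X,\theta)$ have bounded difference, if $g$ is smooth, and if $\Theta$ is a product of $n-1$ closed positive $(1,1)$-currents, then
$$\int_X(u-v)\,dd^cg\wedge\Theta=\int_Xg\,(\theta_u\wedge\Theta-\theta_v\wedge\Theta),$$
see \cite{Xia19} and \cite[Theorem~1.2]{Lu21}. These references assume that the classes are big; add $\varepsilon\omega$ to each current and let $\varepsilon\to0$.
\item If $\{\theta\}$ is big and $u_i$ increases to $u$ almost everywhere, where all these $\theta$-psh functions have the same singularity type, then
$$\int_X\min(u-u_i,1)\,\theta_{u_i}^n\to0.$$
Indeed, $u_i\to u$ in capacity and the total masses agree, so this follows from the lower semicontinuity theorem in \cite[\S2]{DDL23}, applied to the quasi-continuous weights $1-\min(u-u_i,1)$.
\end{enumerate}

\subsection{Envelopes}

Assume that $\{\theta\}$ is big. The first two of the following facts are in \cite[\S2]{DDL23}, and the third is in \cite{Tos18,CZ19}.

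\begin{enumerate}[\normalfont (E1)]
\item If $g$ is quasi-continuous and $P_\theta(g)\in\PSH(X,\theta)$, then $P_\theta(g)\leq g$ outside a pluripolar set, and $\theta_{P_\theta(g)}^n$ is carried by $\{P_\theta(g)=g\}$.
\item If $u\leq v$ are $\theta$-psh, then $\mathbf 1_{\{u=v\}}\theta_u^n\leq\mathbf 1_{\{u=v\}}\theta_v^n$.
\item If $\{\theta\}$ is K\"ahler and $g$ is smooth, then $P_\theta(g)$ is of class $C^{1,1}$. In particular, $\theta_{P_\theta(g)}=\theta+dd^cg$ almost everywhere on $\{P_\theta(g)=g\}$.
\end{enumerate}

\subsection{Slicing}\label{subsec:slicing}

Let $\Lambda$ be a basepoint free linear system with class $H\neq0$. Pulling back a Fubini--Study metric, we obtain a hermitian metric on the corresponding line bundle with curvature form $\omega_H\geq0$.

If $H^2\neq0$, then the members of $\Lambda$ are connected, and we let $M\subseteq\Lambda$ be the open set of smooth members. If $H^2=0$, then the Stein factorisation of the morphism defined by $\Lambda$ is a fibration over a curve, and we let $M$ be its set of regular values. In both cases $M$ parametrises smooth connected divisors $S$ whose class is $H/e$ for some integer $e\geq1$. If a property holds for almost every $S\in M$, then it holds for every component of almost every member of $\Lambda$.

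For a smooth probability measure $\lambda$ with compact support in $M$, set
$$\omega_\lambda:=\int_M[S]\,d\lambda(S).$$
This is a smooth closed form in the class $H/e$. In the first case this holds because the incidence variety is smooth over $X$, and in the second case $\omega_\lambda$ is the pullback of $\lambda$.

\begin{lemma}\label{lem:fubini}
Let $v\in\PSH(X,\theta)$, let $\Gamma$ be a product of $n-k-1$ smooth closed semipositive $(1,1)$-forms, and let $h$ be a bounded Borel function. Then $v|_S\not\equiv-\infty$ for almost every $S$, and
$$\int_Xh\,\theta_v^k\wedge\Gamma\wedge\omega_\lambda=\int_M\bigg(\int_Sh\,(\theta_v|_S)^k\wedge\Gamma\bigg)d\lambda(S).$$
\end{lemma}

\begin{proof}
The first claim holds since $v$ is integrable. The second is an equality of measures and is local, so we may replace $\theta_v$ by $dd^cv$ for a psh function $v$ on a ball. For smooth $v$ it is the definition of $\omega_\lambda$. For bounded $v$, take smooth psh functions decreasing to $v$. The products converge weakly on the ball and on each $S$ by the Bedford--Taylor theorem, and their masses on the slices are locally uniformly bounded by the Chern--Levine--Nirenberg inequality. We conclude by dominated convergence. In general, apply the bounded case to $\max(v,-j)$ on the set $\{v>-j\}$, and let $j\to\infty$.
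\end{proof}

\section{Leading measures}\label{sec:leading}

We keep the notation of the previous section, and set $\alpha:=\{\theta\}$. If $\alpha$ is not big, then $\theta_v^n=0$ for all $v\in\PSH(X,\theta)$. In this section we introduce a substitute for this measure.

For $0<\varepsilon\leq1$ set
$$\theta^\varepsilon:=\theta+\varepsilon\omega_H+\varepsilon^{n+1}\omega.$$
The class of $\theta^\varepsilon$ is big. If $v\in\PSH(X,\theta)$ has minimal singularities, then $(\theta^\varepsilon_v)^n$ is a sum, with multinomial coefficients, of the terms
$$\varepsilon^{\,l+(n+1)(n-k-l)}\ \theta_v^k\wedge\omega_H^l\wedge\omega^{n-k-l},\qquad k,l\geq0,\quad k+l\leq n.$$
The exponents of $\varepsilon$ are pairwise distinct, and by (N1) the masses of the terms do not depend on $v$.

\begin{definition}
The \emph{leading pair} is the pair $(k,l)$ with the smallest exponent among those whose term is non-zero. The \emph{leading measure} $\mu_v$ is the probability measure proportional to $\theta_v^k\wedge\omega_H^l\wedge\omega^{n-k-l}$.
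\end{definition}

Let $a(\varepsilon)$ be the total mass of $(\theta^\varepsilon_v)^n$. By construction,
\begin{equation}\label{eq:leading}
a(\varepsilon)^{-1}(\theta^\varepsilon_v)^n\longrightarrow\mu_v\quad\text{in total variation as }\varepsilon\to0.
\end{equation}

The first result is a quantitative domination principle.

\begin{lemma}\label{lem:domination}
Let $u,v\in\PSH(X,\theta)$ satisfy $V-A\leq v\leq u$. Let $b>1$, and assume that
$$\mu_v\big(\{v<u-1/b\}\big)<b^{-n}.$$
Then there exists $w\in\PSH(X,\theta)$ such that
$$\sup\nolimits_Xw\geq-A-1\quad\text{and}\quad v\geq\big(1-\tfrac1b\big)u+\tfrac1bw\ \text{ on }X.$$
\end{lemma}

\begin{proof}
Set $g:=v-(b-1)(u-v)$ and $w_\varepsilon:=P_{\theta^\varepsilon}(g)$, where $\varepsilon$ runs through a sequence decreasing to zero. Since $u-v$ is bounded, we have $v-C\leq w_\varepsilon\leq v$ with $C$ independent of $\varepsilon$. Hence $(\theta^\varepsilon_{w_\varepsilon})^n$ has mass $a(\varepsilon)$, and by (E1) it is carried by $K_\varepsilon:=\{w_\varepsilon=g\}$.

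The $\theta^\varepsilon$-psh function $(1-\frac1b)u+\frac1bw_\varepsilon$ is at most $v$, with equality on $K_\varepsilon$. Therefore (E2) and multilinearity give
$$b^{-n}(\theta^\varepsilon_{w_\varepsilon})^n\leq\mathbf 1_{K_\varepsilon}(\theta^\varepsilon_v)^n,$$
and so $\liminf\mu_v(K_\varepsilon)\geq b^{-n}$ by \eqref{eq:leading}.

The functions $w_\varepsilon$ decrease to a $\theta$-psh function $w$ with $(1-\frac1b)u+\frac1bw\leq v$. Outside a pluripolar set the sets $K_\varepsilon$ decrease, so $\mu_v(\{w=g\})\geq b^{-n}$. By the hypothesis there is a point $x$ with
$$V(x)>-\infty,\qquad w(x)=g(x),\qquad u(x)-v(x)\leq1/b.$$
At this point $w(x)\geq v(x)-1\geq V(x)-A-1$. We conclude by \eqref{eq:V}.
\end{proof}

The same method shows that the leading measure involves $\omega_H$, unless there is an obvious obstruction.

\begin{lemma}\label{lem:l}
If $\alpha$ is not $H$-big, then the leading pair $(k,l)$ satisfies $l\geq1$.
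\end{lemma}

\begin{proof}
Assume that $l=0$. Then $a(\varepsilon)\geq c_0\varepsilon^{(n+1)(n-k)}$ for some $c_0>0$. Every pair $(k',l')$ with $k'+l'>k$ has a smaller exponent than $(k,0)$, so its term vanishes.

Let $s$ be a section defining a member of $\Lambda$, and set $\ell_j:=\frac12\log(|s|^2+1/j)$. The form $\omega_j:=\omega_H+dd^c\ell_j$ is smooth and semipositive. For $0<c\leq1$, consider the positive measure
\begin{equation}\label{eq:difference}
(\theta^\varepsilon_V+c\,\omega_j)^n-(\theta_V^\varepsilon)^n.
\end{equation}
By (N1) its mass does not depend on $j$. Each non-zero term in its expansion contains a factor $c$ and at least $n-k$ factors $\varepsilon^{n+1}\omega$. Thus we may fix $c>0$ such that \eqref{eq:difference} has mass at most $a(\varepsilon)/2$ for all $\varepsilon$ and $j$.

Set $g_j:=V+c\ell_j$ and $w_{j,\varepsilon}:=P_{\theta^\varepsilon}(g_j)$. Both functions have the singularity type of $V$, and both are $(\theta^\varepsilon+c\,\omega_H)$-psh. By (E1) and (E2) we have
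$$(\theta^\varepsilon_{w_{j,\varepsilon}})^n\leq\mathbf 1_{\{w_{j,\varepsilon}=g_j\}}(\theta^\varepsilon_V+c\,\omega_j)^n.$$
Hence the contact set has $(\theta_V^\varepsilon)^n$-measure at least $a(\varepsilon)/2$. Letting $\varepsilon\to0$ as in the previous proof, we get $\theta$-psh functions $w_j\leq g_j$, decreasing in $j$, such that $\mu_V(\{w_j=g_j\})\geq1/2$.

Since $\mu_V$ does not charge pluripolar sets, there exists $A$ with
$$\mu_V\big(\{V+c\log|s|<-A\}\big)<1/2.$$
Therefore $\sup_Xw_j\geq-A$ for all $j$, and $w:=\lim w_j$ is a $\theta$-psh function with $w\leq c\log|s|$. By Siu's decomposition the current $\theta_w-c[\operatorname{div}s]$ is positive, so $\alpha$ is $H$-big.
\end{proof}

\section{The maximum principle}

In this section we prove Theorem~\ref{thm:C}. The main point is that integrals of differences of potentials against leading measures can be computed on a general divisor.

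\begin{proof}[Proof of Theorem~\ref{thm:C}]
If $T\in\alpha-cH$ is a closed positive current and $D\in\Lambda$, then a potential of $T+c[D]$ is $-\infty$ on $D$. So (a) and (b) exclude each other. We assume that $\alpha$ is not $H$-big, and we prove (b) for almost every $S\in M$, in the notation of \S\ref{subsec:slicing}.

\medskip

\emph{Step 1.}
Let $(k,l)$ be the leading pair. By Lemma~\ref{lem:l} we may define
$$\Gamma:=\omega_H^{l-1}\wedge\omega^{n-k-l}.$$
Let $u,v\in\PSH(X,\theta)$ have minimal singularities. We claim that
\begin{equation}\label{eq:slice}
\int_X(u-v)\,\theta_v^k\wedge\Gamma\wedge\omega_H=e\int_S(u-v)\,(\theta_v|_S)^k\wedge\Gamma
\end{equation}
for almost every $S$.

The pair $(k+1,l-1)$ has a smaller exponent than $(k,l)$. Hence by (N1) the positive measures $\theta_u\wedge\theta_v^k\wedge\Gamma$ and $\theta_v^{k+1}\wedge\Gamma$ vanish. For a measure $\lambda$ as in \S\ref{subsec:slicing}, write $e\,\omega_\lambda=\omega_H+dd^cg$ with $g$ smooth. Then (N2) yields
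$$\int_X(u-v)\,dd^cg\wedge\theta_v^k\wedge\Gamma=0.$$
By Lemma~\ref{lem:fubini}, the $\lambda$-average of the right hand side of \eqref{eq:slice} is therefore equal to the left hand side. As $\lambda$ is arbitrary, the claim follows.

\medskip

\emph{Step 2.}
In this step we choose $S$ and prove the implication in (b).

Let $\sD$ be the set of envelopes $P_\theta(f)$, where $f$ runs through a countable dense subset of $C^0(X)$. These functions have minimal singularities. Every $\psi\in\PSH(X,\theta)$ is a decreasing limit of elements of $\sD$, since $\psi\leq P_\theta(f)\leq f$ whenever $\psi\leq f$. Almost every $S$ satisfies $V|_S\not\equiv-\infty$ and \eqref{eq:slice} for all $u,v\in\sD$. We fix such a divisor for the rest of the proof.

Let $\varphi\leq\psi$ on $S$, where we allow the restrictions to be identically $-\infty$. It suffices to show that $\varphi\leq v$ for each $v\in\sD$ with $v\geq\psi$. Set $u:=\max(\varphi,v)$, so that $u=v$ on $S$, and choose $u_i\in\sD$ decreasing to $u$. Applying \eqref{eq:slice} to $u_i$ and $v$ and passing to the limit, we obtain
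$$\int_X(u-v)\,d\mu_v=0.$$
Thus Lemma~\ref{lem:domination} applies for every $b>1$. It gives $\theta$-psh functions $w_b$, whose suprema are bounded from below, such that $u-v\leq(u-w_b)/b$. We integrate against $\omega^n$ and let $b\to\infty$. This shows that $u=v$, as required.

If we had $\varphi|_S\equiv-\infty$, then we would get $\varphi\leq V-A$ for every $A$, which is absurd. Hence the restriction map is well defined. It follows that there is a constant $C$ such that
\begin{equation}\label{eq:sup}
\sup\nolimits_X\varphi\leq\sup\nolimits_S\varphi+C\quad\text{for all }\varphi\in\PSH(X,\theta).
\end{equation}
Otherwise there would be $\varphi_i$ with $\sup_X\varphi_i=0$ and $\sup_S\varphi_i\leq-4^i$, and the $\theta$-psh function $\sum_{i\geq1}2^{-i}\varphi_i$ would be $-\infty$ on $S$.

\medskip

\emph{Step 3.}
Let $u_i\geq V-A$ be $\theta$-psh functions which increase to $u\in\PSH(X,\theta)$ almost everywhere on $X$. We show that $u_i\to u$ in $L^1(S)$.

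Fix $b>1$. The measure $\mu_{u_i}$ is bounded by a fixed multiple of $(\theta^1_{u_i})^n$, so by (N3) the hypothesis of Lemma~\ref{lem:domination} holds for $u_i\leq u$ when $i$ is large. We obtain $w_i\in\PSH(X,\theta)$ with $\sup_Xw_i\geq-A-1$ and
$$u_i\geq\big(1-\tfrac1b\big)u+\tfrac1bw_i.$$
This inequality holds at every point, and in particular on $S$. By \eqref{eq:sup} and by compactness on $S$, the integrals $\int_Sw_i\,\omega^{n-1}$ are bounded from below independently of $i$ and $b$. Therefore
$$\limsup_{i\to\infty}\int_S(u-u_i)\,\omega^{n-1}\leq C'/b,$$
and we let $b\to\infty$.

\medskip

\emph{Step 4.}
Finally, let $\varphi_i\to\varphi$ in $\PSH(X,\theta)$. By \eqref{eq:sup}, the restrictions $\varphi_i|_S$ are relatively compact in $\PSH(S,\theta)$. We may assume that they converge to a function $\psi$, and we have to show that $\psi=\varphi|_S$. Since $\limsup\varphi_i\leq\varphi$ at every point, we have $\psi\leq\varphi|_S$.

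Let $f>\psi$ be a continuous function on $S$. By Hartogs' lemma we may assume that $\varphi_i\leq f$ on $S$ for all $i$. The functions
$$u_i:=\max(V+\min f,\varphi_1,\dots,\varphi_i)$$
are at most $f$ on $S$, and they increase almost everywhere to a $\theta$-psh function $u\geq\varphi$. By Step 3 we have $u\leq f$ on $S$. As $f$ is arbitrary, this gives $\varphi|_S\leq\psi$.
\end{proof}

\section{Extension along a pencil}

In this section we prove Theorem~\ref{thm:A} and Corollary~\ref{cor:B}. Let $X$, $\alpha$, $\nu$, $\Lambda$ and $H$ be as in Theorem~\ref{thm:A}. If $\nu=0$, then $\alpha=0$ and there is nothing to prove. So we assume that $\nu\geq1$, and hence $n=\dim X\geq3$. Fix a smooth form $\theta\in\alpha$ and a K\"ahler form $\omega$.

The members of $\Lambda$ are connected since $H^2\neq0$. The class $\alpha^\nu\cdot H^2$ contains a non-zero positive current, so
$$\alpha^\nu\cdot H^2\cdot\{\omega\}^{n-\nu-2}>0.$$
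As $\alpha^{\nu+1}=0$, for every $c>0$ we obtain
$$(\alpha-cH)\cdot\alpha^\nu\cdot H\cdot\{\omega\}^{n-\nu-2}<0.$$
Therefore $\alpha$ is not $H$-big, and $\alpha|_S$ is not $H|_S$-big for any smooth $S\in\Lambda$. Thus Theorem~\ref{thm:C}(b) holds both on $X$ and on $S$.

\subsection{Envelopes along the base locus}

Let $\mathfrak F$ be the manifold of flags $x=(S,\ell)$, where $\ell\subseteq\Lambda$ is a pencil whose base scheme $B$ is smooth of codimension two, and $S\in\ell$ is a smooth member. For fixed $S$, the pencils through $S$ correspond to the members $B$ of the linear system cut out by $\Lambda$ on $S$.

For $f\in C^\infty(X)$ and $\delta>0$, set
$$P_{x,\delta}(f):=\sup\big\{\varphi\in\PSH(S,\theta)\mid\varphi\leq f\text{ on }S\cap\{\dist(\cdot,B)<\delta\}\big\}.$$
Since the constraint is imposed on a non-empty open set, $P_{x,\delta}(f)$ is itself $\theta$-psh and satisfies the constraint. It increases as $\delta$ decreases.

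\begin{definition}
The flag $x$ is \emph{regular} if
$$\beta(x):=\sup_{\delta>0}\ \sup_SP_{x,\delta}(0)<\infty.$$
In that case we let $P_x(f)\in\PSH(S,\theta)$ be the $L^1$-limit of $P_{x,\delta}(f)$ as $\delta\to0$.
\end{definition}

\begin{lemma}\label{lem:measurable}
Almost every flag is regular. For each $f\in C^\infty(X)$, the set $\mathfrak F_f$ of regular flags $x$ such that $P_x(f)$ is the restriction of an element of $\PSH(X,\theta)$ is Lebesgue measurable.
\end{lemma}

\begin{proof}
We identify a function $\varphi$ on $S$ with the measure $\varphi\,\omega^{n-1}\wedge[S]$ on $X$. If $x_i\to x$, then the functions $P_{x_i,\delta}(f)$ are relatively compact, as one sees in local product charts of the universal family. Each limit is a competitor in the definition of $P_{x,\delta}(f)$. So the integral of $P_{x,\delta}(f)$ against any non-negative continuous function is upper semicontinuous in $x$. It follows that $P_{x,\delta}(f)$, $\beta(x)$ and $P_x(f)$ are Borel functions of $x$.

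For every smooth $S$ and almost every $B$, the inequality \eqref{eq:sup}, applied on $S$ to a component of $B$, shows that $\beta(x)<\infty$. The first statement follows by Fubini's theorem.

The map $(x,\Phi)\mapsto\Phi|_S$ on $\mathfrak F\times\PSH(X,\theta)$ is Borel where it is defined, again by upper semicontinuity. So $\mathfrak F_f$ is the projection of a Borel set. It is therefore analytic in the sense of descriptive set theory, and hence Lebesgue measurable \cite[Theorem~21.10]{Kec95}.
\end{proof}

\subsection{The extension theorem}

The following proposition is the heart of the paper.

\begin{proposition}\label{prop:pencil}
Let $\ell=\{S_t\}_{t\in\PP^1}$ be a pencil such that the flag $x_t=(S_t,\ell)$ is regular for almost every $t$, and let $f\in C^\infty(X)$. Then there exists $\Phi\in\PSH(X,\theta)$ such that
$$\Phi|_{S_t}=P_{x_t}(f)\quad\text{for almost every }t.$$
\end{proposition}

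\begin{proof}
\emph{Step 1.}
In this step we construct a sequence of envelopes.

Let $s_0,s_1$ be sections spanning $\ell$, and set $r:=(|s_0|^2+|s_1|^2)^{1/2}$. Let $\tX\subseteq X\times\PP^1$ be the blowup of $B$, with projections $p\colon\tX\to X$ and $q\colon\tX\to\PP^1$ and exceptional divisor $E=B\times\PP^1$. We identify $q^{-1}(t)$ with $S_t$, and we omit $p^*$ from the notation. Let $\sigma$ be the Fubini--Study form of mass one on $\PP^1$. Outside $E$ we have
\begin{equation}\label{eq:logr}
dd^c\log r=q^*\sigma-\omega_H\leq q^*\sigma.
\end{equation}

For each $j\geq1$, choose a smooth function $\chi_j$ on $\R$ which vanishes near $-\infty$ and satisfies
$$0\leq\chi_j'\leq4^{-j}\quad\text{and}\quad\chi_j(\log2^{-j})\geq j.$$
Define a smooth function and a smooth form on $\tX$ by
$$g_j:=f+\chi_j(\log r),\qquad\theta_{j,\varepsilon}:=\theta+\varepsilon\omega+2^{-j}q^*\sigma.$$
Since $\alpha$ is nef, the class of $\theta_{j,\varepsilon}$ is K\"ahler for $\varepsilon>0$. Set
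$$U_{j,\varepsilon}:=P_{\theta_{j,\varepsilon}}(g_j)\geq V+\min f.$$
As $\varepsilon\to0$, these functions decrease to a $\theta_{j,0}$-psh function $U_{j,0}$.

For almost every $t$, the restriction of $U_{j,0}$ to $S_t$ is $\theta$-psh, and it is at most $f$ near $B$. Hence
\begin{equation}\label{eq:upper}
U_{j,0}|_{S_t}\leq P_{x_t}(f)\leq\beta(x_t)+\max f.
\end{equation}
So the functions $U_{j,0}$ are bounded from above, uniformly in $j$, on a fixed subset of $\tX$ of positive measure. They are all $(\theta+q^*\sigma)$-psh, so there is a constant $C_0$ with $\sup U_{j,0}<C_0$ for all $j$. Choose $0<\varepsilon_j\leq2^{-j}$ so small that $U_j:=U_{j,\varepsilon_j}$ satisfies
$$\sup U_j<C_0\quad\text{and}\quad\|U_j-U_{j,0}\|_{L^1}\leq2^{-j}.$$
We have $g_j\geq\min f+j$ on $\{r\geq2^{-j}\}$. Thus for large $j$ the contact set satisfies
\begin{equation}\label{eq:contact}
K_j:=\{U_j=g_j\}\subseteq\{r<2^{-j}\}.
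\end{equation}

\medskip

\emph{Step 2.}
By (E3), the form $R_j:=\theta_{j,\varepsilon_j}+dd^cU_j\geq0$ has bounded coefficients. We show that there is a constant $C$, independent of $j$, such that for large $j$ we have
\begin{equation}\label{eq:pointwise}
R_j^n\leq n\,(2^{-j}+C4^{-j})\,\mathbf 1_{K_j}\,R_j^{n-1}\wedge q^*\sigma.
\end{equation}
By (E1) and (E3) it is enough to check this at points of $K_j\setminus E$ where $R_j=\theta_{j,\varepsilon_j}+dd^cg_j$.

Cover $E$ by finitely many charts with coordinates $(z,y,t)$ in which
$$p(z,y,t)=(z,y,ty)\quad\text{and}\quad q(z,y,t)=t.$$
There $r=|y|e^\gamma$ for a smooth function $\gamma$. Near $E$ there is a bounded function $a$ such that the $(1,0)$-vector $\xi:=\partial_t+ay\,\partial_y$ satisfies $\partial\log r(\xi)=0$. Note that $|dp(\xi)|=O(r)$.

Write $\eta[\xi]$ for the value on $\xi$ of the hermitian form associated with a real $(1,1)$-form $\eta$. Since $\theta+\varepsilon_j\omega+dd^cf$ is a bounded form on $X$, we have
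$$(\theta+\varepsilon_j\omega+dd^cf)[\xi]\leq C_1r^2\,q^*\sigma[\xi].$$
The term of $dd^c\chi_j(\log r)$ involving $\chi_j''$ vanishes on $\xi$, so \eqref{eq:logr} gives
$$\big(dd^c\chi_j(\log r)\big)[\xi]\leq4^{-j}q^*\sigma[\xi].$$
Together with \eqref{eq:contact} this yields $R_j[\xi]\leq(2^{-j}+C4^{-j})\,q^*\sigma[\xi]$. Complete $\xi$ to a basis by vectors in $\ker dq$. For the semipositive form $R_j$ we have
$$\det R_j\leq R_j[\xi]\cdot\det(R_j|_{\ker dq}),$$
and \eqref{eq:pointwise} follows.

\medskip

\emph{Step 3.}
In this step we show that most of the fibrewise mass lies on $K_j$. Set $\alpha_j:=\alpha+\varepsilon_j\{\omega\}$ and $v_j:=\alpha_j^{n-1}\cdot H>0$. For smooth $S_t$, the measure $(R_j|_{S_t})^{n-1}$ has mass $v_j$. Define
$$\eta_j(t):=\frac1{v_j}\int_{S_t\setminus K_j}(R_j|_{S_t})^{n-1}.$$
Since $\alpha$ is nef, we have
$$\int_{\tX}R_j^n=\alpha_j^n+n\,2^{-j}v_j\geq n\,2^{-j}v_j.$$
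Integrating \eqref{eq:pointwise} and dividing by $nv_j$, we obtain
$$2^{-j}\leq(2^{-j}+C4^{-j})\bigg(1-\int_{\PP^1}\eta_j\,\sigma\bigg).$$
Thus $\int\eta_j\,\sigma\leq C2^{-j}$, however small $v_j$ may be. In particular,
\begin{equation}\label{eq:eta}
\eta_j(t)\to0\quad\text{for almost every }t.
\end{equation}

\medskip

\emph{Step 4.}
We now pass to the limit. Since $V+\min f\leq U_j\leq C_0$, along a subsequence both $U_j$ and $U_{j,0}$ converge almost everywhere to a $\theta$-psh function on $\tX$. This function is the pullback of some $\Phi\in\PSH(X,\theta)$.

Fix $t$ such that $x_t$ is regular, such that \eqref{eq:eta} holds, and such that the convergence holds almost everywhere on $S_t$. This excludes a null set. By \eqref{eq:upper} we have $\Phi|_{S_t}\leq P_{x_t}(f)$. It remains to prove that $\Phi|_{S_t}\geq\varphi$, where $\varphi:=P_{x_t,\delta}(f)$ and $\delta>0$ is arbitrary.

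We have $\varphi\leq f\leq g_j$ near $B$, while $g_j\to+\infty$ uniformly outside any neighbourhood of $B$. So $\varphi\leq g_j$ on $S_t$ for large $j$. Let $\lambda$ be the probability measure on $S_t$ proportional to $\omega^{n-1}$. By \cite{Yau78} there are smooth $(\theta+\varepsilon_j\omega)$-psh functions $\rho_j$ on $S_t$ with
$$(\theta+\varepsilon_j\omega+dd^c\rho_j)^{n-1}=v_j\lambda\quad\text{and}\quad\sup\rho_j=\min f.$$
They are $(\theta+\omega)$-psh, so $\int|\varphi-\rho_j|\,d\lambda\leq C_2$ with $C_2$ independent of $j$.

For $0<\tau<1$ set $\psi_j:=(1-\tau)\varphi+\tau\rho_j$. Then $\psi_j\leq g_j$, so the set $\{U_j<\psi_j\}\subseteq S_t$ is disjoint from $K_j$. The comparison principle on $S_t$, applied to the bounded potentials $U_j$ and $\max(\psi_j,U_j-1)$, gives
$$\tau^{n-1}v_j\,\lambda\big(\{U_j<\psi_j\}\big)\leq\int_{\{U_j<\psi_j\}}(\theta+\varepsilon_j\omega+dd^c\psi_j)^{n-1}\leq v_j\,\eta_j(t).$$
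Hence for every $\kappa>0$ we have
$$\lambda\big(\{U_j<\varphi-\kappa\}\big)\leq\tau^{1-n}\eta_j(t)+C_2\tau/\kappa.$$
We let $j\to\infty$ and then $\tau\to0$. It follows that $\Phi\geq\varphi$ almost everywhere on $S_t$, and thus everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix a countable set of smooth functions which is dense in $C^0(X)$. By Lemma~\ref{lem:measurable}, almost every pencil satisfies the hypothesis of Proposition~\ref{prop:pencil}. Hence each set $\mathfrak F_f$ has full measure. By Fubini's theorem and Theorem~\ref{thm:C}, almost every $S\in\Lambda$ lies in a flag $x=(S,\ell)$ with the following properties:
\begin{enumerate}[\normalfont (i)]
\item the conclusion of Theorem~\ref{thm:C}(b) holds for $S\subseteq X$,
\item it also holds for each component of $B\subseteq S$,
\item $x\in\mathfrak F_f$ for every $f$ in our countable set.
\end{enumerate}

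We claim that $\PSH(X,\theta)\to\PSH(S,\theta)$ is surjective for such $S$. Let $\varphi\in\PSH(S,\theta)$. Choose a decreasing sequence $f_i$ in our countable set such that $f_i>\varphi$ on $B$ and $f_i\to\varphi$ pointwise on $B$. By upper semicontinuity $\varphi<f_i$ near $B$, so $P_x(f_i)\geq\varphi$. By the continuity in (ii) we have $P_x(f_i)\leq f_i$ on $B$. Hence $P_x(f_i)$ decreases to a $\theta$-psh function which is at least $\varphi$ on $S$ and at most $\varphi$ on $B$. By the maximum principle in (ii), this limit is $\varphi$.

By (iii) we may write $P_x(f_i)=\Phi_i|_S$ with $\Phi_i\in\PSH(X,\theta)$. The sequence $\Phi_i$ is decreasing by (i). Its limit restricts to $\varphi$, which proves the claim.

By (i), restriction is continuous and injective on potentials. Moreover, $\Phi'\leq\Phi+C$ holds on $X$ if and only if it holds on $S$. Passing to currents, we obtain a continuous affine bijection of compact sets which preserves the comparison of singularities in both directions.
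\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The restriction of $\alpha$ to a smooth complete intersection of dimension at least $\nu$ is nef of numerical dimension $\nu$. It is not big if the dimension exceeds $\nu$. So (a) follows by repeated use of Theorem~\ref{thm:C}, and (b) by repeated use of Theorem~\ref{thm:A}.
\end{proof}

\section{Vanishing and nonvanishing results}

In this section we prove Theorem~\ref{thm:D} and Corollary~\ref{cor:E}. We use the following special case of \cite[Theorem~1.11]{Che21}.

\begin{theorem}\label{thm:Chen}
Let $\omega_0$ and $\chi$ be K\"ahler forms on a compact complex manifold $X$ of dimension $n$, and let $c>c'>0$. Assume that
$$p\int_Z\chi\wedge\omega_0^{p-1}\leq c'\int_Z\omega_0^p$$
for every subvariety $Z\subseteq X$ of dimension $1\leq p\leq n$. Then there exist a K\"ahler form $\omega\in\{\omega_0\}$ and a constant $f\geq0$ such that
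$$\tr_\omega\chi+f\,\frac{\chi^n}{\omega^n}=c.$$
In particular, $\tr_\omega\chi\leq c$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Set $n:=\dim X$, $\nu:=\nd(L)$ and $N:=n+1$. For $0<\varepsilon<1/N$, choose K\"ahler forms
$$\omega_0\in c_1(A+NL)\quad\text{and}\quad\chi\in c_1(L+\varepsilon A).$$
Let $Z$ be a subvariety of dimension $p$. The numbers $L^i\cdot A^{p-i}\cdot Z$ are non-negative, and they vanish for $i>\nu$. Therefore
$$p\,NL\cdot(A+NL)^{p-1}\cdot Z=\sum_ii\binom pi(NL)^i\cdot A^{p-i}\cdot Z\leq\nu\,(A+NL)^p\cdot Z.$$
So Theorem~\ref{thm:Chen} applies with $c'=\nu/N+n\varepsilon$ and $c=c'+\varepsilon$. We obtain a K\"ahler form $\omega\in c_1(A+NL)$ with $\tr_\omega\chi\leq c$.

Set $a:=(1+\varepsilon)/(1-N\varepsilon)$ and $b:=aN+1$. Then $\Theta:=a\omega-b\chi$ represents $c_1(A-L)$, so it is the curvature of a hermitian metric on $\sO_X(A-L)$. Since $\chi$ is positive, the sum of any $q$ eigenvalues of $\Theta$ with respect to $\omega$ is at least $aq-bc$. For $q\geq\nu+1$ we have
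$$\lim_{\varepsilon\to0}(aq-bc)=q-\nu-\frac\nu N>0.$$
Hence for small $\varepsilon$ the curvature operator in the Bochner--Kodaira--Nakano formula is positive definite on $(n,q)$-forms, see \cite[Chapter~VII]{Dem12}. This proves the vanishing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
We first show (a). Let $P\in\Pic^\tau(X)$ and $m\geq0$. By Theorem~\ref{thm:D} and Serre duality, $H^i(X,mL+P-S)=0$ for $i\leq1$. Thus
$$H^0(X,mL+P)\simeq H^0\big(S,(mL+P)|_S\big).$$
For $P=0$ this gives the isomorphism of section rings. The statement on numerical equivalence follows since $\Pic^\tau(X)\simeq\Pic^\tau(S)$ by the Lefschetz hyperplane theorem. If $L|_S$ is semiample, then the base locus of some multiple of $L$ is disjoint from $S$, and hence finite. So $L$ is semiample by the Zariski--Fujita theorem \cite[Remark~2.1.32]{Laz04}. The converse is clear.

Now we show (b). Theorem~\ref{thm:D} on $S$ and Serre duality give
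$$H^1\big(S,(mL+jS)|_S\big)=0\quad\text{for }m\geq0,\ j<0.$$
By Fujita's vanishing theorem \cite[Theorem~1.4.35]{Laz04}, there is an integer $j_0$ such that $(mL+jS)|_S$ has no higher cohomology for $m\geq0$ and $j\geq j_0$. Consider the exact sequences
$$0\to\sO_X\big(mL+(j-1)S\big)\to\sO_X(mL+jS)\to\sO_S(mL+jS)\to0.$$
Descending induction from $j\gg0$ shows that $H^q(X,mL+jS)=0$ for $q\geq2$ and $j\geq j_0$. Ascending induction from $j\ll0$ shows that, for all $j$,
$$h^1(X,mL+jS)\leq\sum_{i=0}^{j_0}h^1\big(S,(mL+iS)|_S\big)=O(m^{n-1}).$$
So for every rational $\varepsilon>0$, all higher cohomology groups of $m(L+\varepsilon S)$ have dimension $o(m^n)$.

By \cite[Theorem~A]{dFKL07}, if a $\Q$-divisor $D$ is not ample, then for small rational $t>0$ some higher cohomology group of the multiples of $D-tS$ has maximal growth. Hence $L+\varepsilon S$ is ample for all rational $\varepsilon>0$, and $L$ is nef. Finally, the numerical dimensions of $L$ and $L|_S$ are both determined by the numbers $L^i\cdot S^{n-i}$, and $L^{n-2}\cdot S^2=0$. So they are equal.
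\end{proof}

\section{Examples}\label{sec:examples}

The first two examples show that the hypotheses of Theorem~\ref{thm:A} cannot be weakened.

\begin{example}
Let $Y$ be a projective manifold of dimension $\nu\geq1$, let $X=Y\times\PP^1$, and let $\alpha$ be the pullback of a K\"ahler class on $Y$. Let $S$ be a smooth ample divisor of degree two over $Y$, so that $\dim S=\nd(\alpha)$. Every current in $\sC(X,\alpha)$ is pulled back from $Y$. Its restriction therefore has the same Lelong number at both points of a general fibre of $S\to Y$. But $\alpha|_S$ is big, so it contains a current with a positive Lelong number at exactly one of these points. Thus restriction is not surjective.
\end{example}

\begin{example}
Let $X$ be the blowup of a line in $\PP^3$ with exceptional divisor $E$, and let $S$ be the strict transform of a smooth quadric containing the line. Such divisors are the general members of a basepoint free ample linear system. The pseudoeffective class $\{E\}$ is rigid, whereas $E|_S$ moves in a ruling of the quadric. Neither $E$ nor $E|_S$ is big, so the maximum principle holds on $X$ and on $S$. Only the nefness required in Proposition~\ref{prop:pencil} fails. Since $E|_S$ is nef of numerical dimension one, the example also shows that the bound in Corollary~\ref{cor:E}(b) cannot be relaxed to $n-2$.
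\end{example}

Finally, Corollary~\ref{cor:B} carries rigidity to manifolds of general type, where the dynamical methods used to prove it are not available.

\begin{example}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n\geq4$, and let $\alpha\neq0$ be a nef class which is isotropic for the Beauville--Bogomolov--Fujiki form. Then $\nd(\alpha)=n$. A general complete intersection $S$ of dimension $n+1$ is simply connected, has ample canonical bundle, and satisfies $\sC(S,\alpha|_S)\simeq\sC(X,\alpha)$. In particular, each of the rigid parabolic classes of \cite{SSV23} on $X$ restricts to a rigid nef class on $S$.
\end{example}

\begin{thebibliography}{BEGZ10}

\bibitem[BEGZ10]{BEGZ10}
S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010), 199--262.

\bibitem[CGZ13]{CGZ13}
D.~Coman, V.~Guedj and A.~Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. \textbf{676} (2013), 33--49.

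\bibitem[Che21]{Che21}
G.~Chen, \emph{The J-equation and the supercritical deformed Hermitian--Yang--Mills equation}, Invent. Math. \textbf{225} (2021), 529--602.

\bibitem[CZ19]{CZ19}
J.~Chu and B.~Zhou, \emph{Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds}, Sci. China Math. \textbf{62} (2019), 371--380.

\bibitem[DDL18]{DDL18}
T.~Darvas, E.~Di~Nezza and C.~H. Lu, \emph{Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity}, Anal. PDE \textbf{11} (2018), 2049--2087.

\bibitem[DDL23]{DDL23}
T.~Darvas, E.~Di~Nezza and C.~H. Lu, \emph{Relative pluripotential theory on compact K\"ahler manifolds}, arXiv:2303.11584.

\bibitem[Dem12]{Dem12}
J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[dFKL07]{dFKL07}
T.~de~Fernex, A.~K\"uronya and R.~Lazarsfeld, \emph{Higher cohomology of divisors on a projective variety}, Math. Ann. \textbf{337} (2007), 443--455.

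\bibitem[DPS94]{DPS94}
J.-P. Demailly, Th.~Peternell and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

\bibitem[EM26]{EM26}
P.~Engel and M.~Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem[GL21]{GL21}
V.~Guedj and C.~H. Lu, \emph{Quasi-plurisubharmonic envelopes 1: uniform estimates on K\"ahler manifolds}, arXiv preprint, 2021.

\bibitem[GZ17]{GZ17}
V.~Guedj and A.~Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics, vol.~26, 2017.

\bibitem[HLL25]{HLL25}
A.~H\"oring, V.~Lazi\'c and C.~Lehn, \emph{Nonvanishing results for K\"ahler varieties}, arXiv preprint, August 2025.

\bibitem[Kec95]{Kec95}
A.~S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

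\bibitem[Lu21]{Lu21}
C.~H. Lu, \emph{Comparison of Monge--Amp\`ere capacities}, Ann. Polon. Math. \textbf{126} (2021), 31--53.

\bibitem[LX24]{LX24}
V.~Lazi\'c and Z.~Xie, \emph{Rigid currents in birational geometry}, arXiv preprint, 2024.

\bibitem[Mat13]{Mat13}
S.~Matsumura, \emph{An ampleness criterion with the extendability of singular positive metrics}, Math. Z. \textbf{273} (2013), 43--54.

\bibitem[OAI26a]{OAI26a}
OpenAI, \emph{Log abundance in characteristic zero}, preprint, github.com/openai/math, 2026.

\bibitem[OAI26b]{OAI26b}
OpenAI, \emph{Numerical semiampleness of nef adjoint classes on compact K\"ahler manifolds}, preprint, github.com/openai/math, 2026.

\bibitem[OAI26c]{OAI26c}
OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, github.com/openai/math, 2026.

\bibitem[Som76]{Som76}
A.~J. Sommese, \emph{On manifolds that cannot be ample divisors}, Math. Ann. \textbf{221} (1976), 55--72.

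\bibitem[SSV23]{SSV23}
N.~Sibony, A.~Soldatenkov and M.~Verbitsky, \emph{Rigid currents on compact hyperk\"ahler manifolds}, arXiv preprint, 2023.

\bibitem[Tos18]{Tos18}
V.~Tosatti, \emph{Regularity of envelopes in K\"ahler classes}, Math. Res. Lett. \textbf{25} (2018), 281--289.

\bibitem[WN19]{WN19}
D.~Witt~Nystr\"om, \emph{Monotonicity of non-pluripolar Monge--Amp\`ere masses}, Indiana Univ. Math. J. \textbf{68} (2019), 579--591.

\bibitem[Xia19]{Xia19}
M.~Xia, \emph{Integration by parts formula for non-pluripolar products}, arXiv preprint, 2019.

\bibitem[Yau78]{Yau78}
S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
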